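\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{itemsep=1.5pt,topsep=3pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\serv}{\operatorname{serv}}
\newcommand{\re}{\operatorname{re}}
\newcommand{\flt}{\operatorname{flt}}
\newcommand{\core}{\operatorname{core}}
\newcommand{\mass}[1]{\lVert #1\rVert}
\newcommand{\cU}{\mathcal U}

\title{A $(3/2+\eps)$-Approximation for the\\ Minimum-Cost 2-Edge-Connected Spanning Subgraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

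\begin{document}
\maketitle

\begin{abstract}
In the minimum-cost 2-edge-connected spanning subgraph problem (2-ECSS), the edges of a graph have nonnegative costs, and each edge may be bought at most once. Khuller and Vishkin gave a 2-approximation in 1992. Smaller factors have since been published for special cases, among them Tree, Forest, and Matching Augmentation.

We give a deterministic polynomial-time $(3/2+\eps)$-approximation for arbitrary nonnegative costs and every fixed $\eps>0$. This also improves the factors $1.9955$, $1.9412$, and $13/8$ for Forest, Path, and Matching Augmentation.

The algorithm is a local search on pairs of disjoint arborescences, guided by the potential of Traub and Zenklusen. Our main contribution is an exchange theorem. Whenever exchanging the current solution for the whole optimum would be noticeably profitable, there is also a profitable exchange of bounded width, and dynamic programming can find one. The proof combines treewidth reduction for small cuts with fractional covers by bridgeless subgraphs of bounded treewidth.
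\end{abstract}

\section{Introduction}\label{sec:intro}

An instance of 2-ECSS is a 2-edge-connected loopless multigraph $G=(V,E)$ with costs $c\in\mathbb Q_{\ge0}^E$. The task is to find a cheapest $F\subseteq E$ such that $(V,F)$ is 2-edge-connected. We denote its cost by $\OPT$.

Khuller and Vishkin~\cite{KV} obtained factor two by bidirecting the edges and buying two disjoint arborescences. Much later work approaches this barrier through special cases in which the zero-cost edges form a spanning tree, a forest, or a matching. One such line, pursued by Bamas, Drygala, and Svensson~\cite{BDS} and by Alimi and M\"omke~\cite{AM}, treats a free matching with unit costs on all other edges. We address the general problem behind these cases.

\paragraph{Main result.}
No restriction on the costs is needed to come arbitrarily close to $3/2$.

\begin{theorem}[main theorem]\label{thm:main}
For every fixed $\eps>0$, there is a deterministic polynomial-time algorithm that, given a 2-ECSS instance with arbitrary nonnegative costs, returns a 2-edge-connected spanning subgraph of cost at most $(3/2+\eps)\,\OPT$.
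\end{theorem}

The same factor follows for Forest, Path, and Matching Augmentation; see Corollary~\ref{cor:fap}.

\subsection{Proof architecture}

Local search for Tree Augmentation~\cite{TZlocal} uses the given tree both to decompose the optimum and to search for improvements. In 2-ECSS there is no such tree, and both the current solution and the optimum may be expanders. Four ingredients take its place.

\paragraph{1. Only small cuts must be respected.}
Let $H$ be the current solution. An exchange may violate cuts that contain at least $C$ edges of $H$, where $C$ is a large constant. After a whole batch of exchanges, all these cuts are repaired together at cost $4c(H)/C$.

\paragraph{2. Exchanges of bounded width.}
An edge set $K$ has bounded width if its endpoints lie in a bounded-treewidth torso of $H\cup K$. Such a set may be large, and its tree decomposition is not known in advance. It can nevertheless be found by dynamic programming over the polynomially many small cuts of $H$.

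\paragraph{3. Solutions of bounded treewidth.}
Even a single cycle can have large width once $H$ is added. We show that a profitable solution glued from bridgeless graphs of bounded treewidth still yields a profitable exchange of bounded width. The relevant small cuts are confined to a part of bounded treewidth, and the large cuts can be covered at negligible cost.

\paragraph{4. Arbitrary solutions.}
We cover each highly connected part of the optimum fractionally by bridgeless subgraphs of bounded treewidth. The cover is lossless, and its members are so spread out that a random sample of them can be joined almost for free. This reduces the general case to the previous one.

\paragraph{Scope.}
The guarantee is relative to the integral optimum, and we prove no bound on the integrality gap of the cut LP. The exponent of the running time grows very quickly with $1/\eps$. The proof imports four known results, stated as Theorems~\ref{thm:edmonds}, \ref{thm:mor}, \ref{thm:jain}, and~\ref{thm:jaeger}, together with standard facts on treewidth.

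\paragraph{Organization.}
Section~\ref{sec:related} reviews earlier work. Section~\ref{sec:alg} states the exchange theorem and gives the algorithm. Section~\ref{sec:tools} collects tools for cuts. Sections~\ref{sec:glue} and~\ref{sec:cover} develop the third and fourth ingredients and prove the exchange theorem. Section~\ref{sec:proof} derives Theorem~\ref{thm:main}, Section~\ref{sec:fap} records the consequences for augmentation, and Section~\ref{sec:disc} lists open questions. Appendix~\ref{app} proves three routine facts.

\section{Related work and positioning}\label{sec:related}

\paragraph{General and bounded costs.}
Factor two is due to Khuller and Vishkin~\cite{KV}, and Jain~\cite{Jain} extended it to survivable network design. Hommelsheim and Kollenberg~\cite{HK} recently obtained $2-1/(5M+3)$ against the cut LP for costs in $[1,M]$. They list arbitrary costs as open. For unit costs, factors below $5/4$ are known~\cite{HLL}.

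\paragraph{Forest, path, and matching augmentation.}
Grandoni, Jabal Ameli, and Traub~\cite{GJT} gave a $1.9973$-approximation for Forest Augmentation. Hommelsheim~\cite{Hom} improved this to $1.9955$, and to $1.9412$ for paths. For matchings, Garg, Hommelsheim, and Megow~\cite{GHM} obtained $13/8$. Against the cut LP, Alimi and M\"omke~\cite{AM} proved the factor $59/33$ for the algorithm of~\cite{BDS}. Table~\ref{tab} compares these guarantees.

\begin{table}[t]
\centering\small
\caption{Selected guarantees for 2-ECSS and its special cases.}\label{tab}
\begin{tabular}{@{}llll@{}}
\toprule
Result & Costs & Guarantee & Benchmark\\
\midrule
\cite{KV,Jain} & arbitrary & $2$ & cut LP\\
\cite{HK} & in $[1,M]$ & $2-1/(5M+3)$ & cut LP\\
\cite{Hom} & free forest, otherwise unit & $1.9955$ & integral optimum\\
\cite{AM} & free matching, otherwise unit & $59/33$ & cut LP\\
\cite{GHM} & free matching, otherwise unit & $13/8$ & integral optimum\\
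\cite{TZlocal} & free spanning tree & $3/2+\eps$ & integral optimum\\
\cite{CDKS} & free spanning tree & $1.49$, randomized & strengthened LP\\
This paper & arbitrary & $3/2+\eps$ & integral optimum\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Augmenting a connected graph.}
Traub and Zenklusen broke factor two for weighted Tree Augmentation~\cite{TZgreedy}. They then reached $3/2+\eps$ for that problem~\cite{TZlocal} and for weighted Connectivity Augmentation~\cite{TZcap}. Cohen-Addad, Drygala, Klein, and Svensson~\cite{CDKS} obtained $1.49$ for trees. Our theorem does not improve the tree case or the unit-cost case.

\paragraph{Technical ingredients.}
The directed relaxation comes from~\cite{KV}. The potential function, and the plan of pairing a decomposition theorem with a dynamic program, come from~\cite{TZlocal,TZcap}. Treating heavily covered cuts separately goes back at least to Adjiashvili~\cite{Adj}, and dynamic programming over small cuts is used for path TSP by Zenklusen~\cite{Zen}. Our main structural tool is the treewidth reduction theorem of Marx, O'Sullivan, and Razgon~\cite{MOR}. We also select cheap layers in the manner of Baker~\cite{Baker} and obtain a convex combination by duality in the manner of Carr and Vempala~\cite{CV}. The new contribution is the exchange theorem and its proof.

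\section{Directed solutions and the local-search algorithm}\label{sec:alg}

Replace every vertex by a zero-cost cycle with one vertex for each incident edge. Adding or contracting these cycles translates solutions in both directions without changing their cost. We therefore assume that $G$ has maximum degree three.

For an edge set or graph $K$, let $\delta_K(S)$ be the set of its edges with exactly one end in $S$, and put $d_K(S)=|\delta_K(S)|$. Fix a root $r$. Let $\vec E$ contain both orientations of every edge, each with the cost of that edge.

\begin{theorem}[Edmonds; see {\cite[Chapter~53]{Sch}}]\label{thm:edmonds}
A digraph contains two arc-disjoint spanning arborescences rooted at $r$ if and only if at least two arcs enter every nonempty $S\subseteq V-r$. These inequalities, together with $0\le y\le1$, define an integral polytope. A cheapest such pair of arborescences can be found in polynomial time.
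\end{theorem}

A \emph{directed solution} is the union $D=A_1\cup A_2$ of two such arborescences in $\vec E$. Its underlying edge set $H$ is 2-edge-connected, because distinct arcs entering a set come from distinct edges. Let $\pi_i$ be an order of $V$ in which every vertex follows its parent in $A_i$. Both orders start at $r$, and each of their prefixes is connected in $H$.

A \emph{demand} is a pair $b=(i,v)$ with $i\in\{1,2\}$ and $v\ne r$. We say that $b$ is \emph{at} $v$, and we identify $b$ with the arc of $A_i$ entering $v$. A \emph{$b$-set} is a vertex set whose $\pi_i$-first vertex is $v$. The arc $b$ enters every $b$-set.

\begin{definition}[service]
Fix an integer $C\ge2$. For $K\subseteq E$, a set $S\subseteq V$ is \emph{$K$-deficient} if
\[
 C\,d_K(S)+d_H(S)<2C .
\]
The set $K$ \emph{serves} a demand $b$ if no $b$-set is $K$-deficient. Let $\serv(K)$ be the set of demands served by $K$.
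\end{definition}

An edge of $H\cap K$ is counted in both terms. A $K$-deficient set is crossed by at most one edge of $K$, and $\serv(K)$ grows with $K$.

For a graph $\Gamma$ and $X\subseteq V(\Gamma)$, the \emph{torso} on $X$ arises from $\Gamma[X]$ by turning the neighborhood of each component of $\Gamma-X$ into a clique. Let $\tw_\Gamma(X)$ denote its treewidth. An edge set $K$ has \emph{width at most $W$} if $\tw_{H\cup K}(X)\le W$ for some set $X$ containing all ends of edges of $K$.

\begin{theorem}[exchange theorem]\label{thm:exchange}
For every $C\ge2$ and $\eps>0$ there is a number $W=W(C,\eps)$ with the following property. Fix any directed solution, nonnegative edge costs $c$, and nonnegative weights $w$ on the demands. Suppose that
\begin{equation}\label{eq:local}
 w(\serv(K))\le c(K)\qquad\text{for every $K\subseteq E$ of width at most $W$.}
\end{equation}
Then the total weight of all demands is at most $(1+\eps)\,c(F)$ for every 2-edge-connected spanning subgraph $F$ of $G$.
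\end{theorem}

\subsection{Finding a profitable exchange}

\begin{proposition}[exchange search]\label{prop:dp}
For fixed $C$ and $W$, one can in polynomial time either find $K\subseteq E$ and $R\subseteq\serv(K)$ with $w(R)>c(K)$, or conclude that \eqref{eq:local} holds.
\end{proposition}
\begin{proof}
Let $K$ have width at most $W$, witnessed by $X$. Contracting the components of $(H\cup K)-X$ gives a graph of treewidth at most $W+1$ and maximum degree at most $3(W+1)$. Put $W'=3(W+1)(W+2)$. By Appendix~\ref{app}, we can recursively bipartition $V$ into sets $T$ with $d_{H\cup K}(T)\le W'$, ending with singletons and with sets that meet no edge of $K$. Sets of the second kind contain no served demand, since each of their singletons is $K$-deficient.

Call $T$ a \emph{tile} if $d_H(T)\le W'$. As $H$ is connected, $\delta_H(T)$ determines $T$ up to complementation. Thus the tiles can be listed in polynomial time.

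A \emph{partial solution} on $T$ consists of a set $K_T$ of edges meeting $T$, at most $W'$ of which leave $T$, and a set of \emph{claimed} demands at vertices of $T$. Its value is the claimed weight minus the cost of the edges of $K_T$ inside $T$. Its \emph{ports} are the ends in $T$ of the edges of $H\cup K_T$ that leave $T$.

Let $Q$ be a set of ports and let $0\le p<2C$ be an integer. Consider the sets $S\subseteq T$ that contain exactly the ports in $Q$ and satisfy $C\,d_{K_T}(S)+d_H(S)\le p$, counting only edges inside $T$. For $i=1,2$ record two numbers:
\begin{itemize}
\item $\mathrm{late}_i(Q,p)$ is the largest position of the $\pi_i$-first vertex of such a set. It is $\infty$ if the empty set qualifies and $-\infty$ if no set does.
\item $\mathrm{early}_i(Q,p)$ is the smallest position of a vertex $v$ such that $(i,v)$ is claimed and one of these sets is an $(i,v)$-set. It is $\infty$ if there is no such vertex.
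\end{itemize}
The \emph{signature} consists of these constantly many numbers and the edges of $K_T$ leaving $T$. There are polynomially many signatures.

Now combine partial solutions on disjoint tiles $T_1,T_2$ that agree on the edges between them. The contribution of these edges to a cut depends only on the port sets $Q_1,Q_2$. Over the choices of $(Q_1,p_1,Q_2,p_2)$ compatible with $(Q,p)$, the new late entry is the maximum of the smaller of the two late entries. The new early entry is the smallest early entry of one side that is less than the late entry of the other side. So the two signatures determine the new signature and the cost of the joining edges.

It therefore suffices to keep one partial solution of maximum value for each tile and signature. Start with all partial solutions on singletons and with the empty partial solution on every tile. The late entries of the latter are found by one minimum-cut computation for each port set and position. Process the tiles by increasing size. On the tile $V$, all claimed demands are served exactly when $\mathrm{early}_i(\emptyset,2C-1)=\infty$ for both $i$. By the first paragraph, the best such entry has value at least $w(\serv(K))-c(K)$ for every $K$ of width at most $W$.
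\end{proof}

\subsection{The algorithm}

\begin{definition}[local-search algorithm]\label{def:alg}
Given $0<\eps\le1$, put $C=\lceil32/\eps^2\rceil$, $W=W(C,\eps)$, and $\alpha=\frac32(1+\eps)$. Start with a cheapest directed solution $D$, and perform $\lceil16/\eps^2\rceil$ phases of the following form.
\begin{enumerate}
\item Compute $H,\pi_1,\pi_2$ from $D$. Give an arc of $D$ on the edge $e$ weight $c_e/2$ if $D$ contains both orientations of $e$, and weight $c_e$ otherwise. Set $K=R=\emptyset$.
\item Apply Proposition~\ref{prop:dp} with costs $\alpha c$ and with the weights of $R$ set to zero. If it returns a pair, add the pair to $(K,R)$ and repeat this step.
\item Let $D'$ consist of $D\setminus R$ and both orientations of all edges of $K$. Treating the arcs of $D'$ as free, compute a cheapest directed solution and make it the new $D$.
\end{enumerate}
Return the cheapest edge set $H$ encountered.
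\end{definition}

Every repetition of Step~2 enlarges $R$, so the running time is polynomial.

\section{Small bonds and bounded treewidth}\label{sec:tools}

From now on, \emph{bounded} means bounded by a function of $C$ and the other constants in force, independently of the graph, the costs, and the weights. We use three standard facts.
\begin{enumerate}[label=(T\arabic*),leftmargin=3em]
\item Each component of $\Gamma-X$ has at most $\tw_\Gamma(X)+1$ neighbors. For a subgraph $\Gamma'$ of $\Gamma$, we have $\tw_{\Gamma'}(X\cap V(\Gamma'))\le\tw_\Gamma(X)$.
\item We have $\tw_\Gamma(X\cup X')\le\tw_\Gamma(X)+1+\max_Y\tw_{\Gamma[Y]}(X'\cap Y)$, where $Y$ ranges over the components of $\Gamma-X$ \cite[Lemma~2.9]{MOR}.
\item Suppose some disjoint vertex sets each have boundedly many leaving edges and each induce a graph of bounded treewidth. If shrinking each set to a vertex gives bounded treewidth, then the original graph has bounded treewidth (Appendix~\ref{app}).
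\end{enumerate}

\begin{theorem}[treewidth reduction {\cite[Lemma~2.11]{MOR}}]\label{thm:mor}
For vertices $s,t$ of a graph $\Gamma$, all inclusion-minimal $s$--$t$ vertex separators of size at most $\Lambda$ are contained in one set $X$ for which $\tw_\Gamma(X)$ is bounded by a function of $\Lambda$.
\end{theorem}

A \emph{bond} of a connected graph is a cut whose two sides are connected. It \emph{splits} $X$ if both sides meet $X$.

\begin{lemma}[small-bond closure]\label{lem:closure}
Let $\Gamma$ be connected and $\tw_\Gamma(X)\le g$. There is a set $Z\supseteq X$, with $\tw_\Gamma(Z)$ bounded in terms of $g$ and $\Lambda$, that contains both ends of every edge of every bond of size at most $\Lambda$ that splits $X$.
\end{lemma}
\begin{proof}
First consider the bonds separating two vertices $s,t$. Subdivide all edges. The subdivision vertices of such a bond form a minimal $s$--$t$ separator. Take the set from Theorem~\ref{thm:mor} and add both neighbors of each subdivision vertex in it. By (T1) this adds boundedly many vertices from each outside component, so the torso keeps bounded treewidth by (T2). The torso in $\Gamma$ on the selected original vertices is a minor of this torso.

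For general $X$, consider a component $Y$ of $\Gamma-X$ and a bond that splits $X$ and has an edge meeting $Y$. Every vertex of $Y$ is joined to a neighbor of $Y$ within its own side. Take the graph formed by the edges meeting $Y$, and identify the neighbors of $Y$ on the two sides to vertices $s$ and $t$. The bond restricts to an $s$--$t$ bond of this graph. Apply the first paragraph to each of the at most $2^{g+1}$ bipartitions of the neighborhood of $Y$, and add the selected vertices of $Y$ to $X$. Facts (T1) and (T2) give the bound.
\end{proof}

\begin{lemma}[bond extraction]\label{lem:bond}
In a connected graph $\Gamma$, every cut separating two vertices contains a bond separating them. If $\Gamma\supseteq H$ has vertex set $V$ and $S$ is an $(i,v)$-set, then there is an $(i,v)$-set $S'$ such that $\delta_\Gamma(S')$ is a bond contained in $\delta_\Gamma(S)$. This bond has an edge at $v$.
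\end{lemma}
\begin{proof}
Let $v\in S$ and $u\notin S$. Let $S_1$ be the component of $\Gamma[S]$ containing $v$, and let $S'$ be the complement of the component of $\Gamma-S_1$ containing $u$. Then $\delta_\Gamma(S')$ is a bond inside $\delta_\Gamma(S)$. For the second statement take $u=r$. The vertices preceding $v$ in $\pi_i$ form a connected set that avoids $S$, so they all lie outside $S'$. One of them is adjacent to $v$.
\end{proof}

Large cuts are handled by rounding. A set function $h$ is \emph{weakly supermodular} if $h(V)=0$ and, for all $S,S'$, the sum $h(S)+h(S')$ is at most $h(S\cap S')+h(S\cup S')$ or at most $h(S\setminus S')+h(S'\setminus S)$. The indicator of the sets that split a given vertex set has this property. Subtracting a cut function preserves it.

\begin{theorem}[Jain \cite{Jain}]\label{thm:jain}
Let $h$ be integer-valued and weakly supermodular on the vertex sets of a multigraph with nonnegative edge costs. If $0\le y\le1$ and $y(\delta(S))\ge h(S)$ for all $S$, then some edge set $P$ with $d_P\ge h$ costs at most twice as much as $y$.
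\end{theorem}

\section{Gluing bridgeless graphs of bounded treewidth}\label{sec:glue}

A \emph{blob} is a connected bridgeless subgraph of $G$, possibly a single vertex. Its \emph{tops} are its $\pi_1$-first and $\pi_2$-first vertices. Let $w^\circ(B)$ be the total weight of the demands at the vertices of $B$ other than its tops.

\begin{theorem}[gluing theorem]\label{thm:glue}
For all integers $\tau,\mu\ge1$ and every $\eps>0$ there is a $W$ such that \eqref{eq:local} implies the following. Let $B_1,\dots,B_k$ be blobs of treewidth at most $\tau$ whose union $B$ is connected, and suppose that every edge lies in at most $\mu$ of them. Then
\[
 w^\circ(B)\le(1+\eps)\sum_j c(B_j).
\]
\end{theorem}

The union $B$ can have large treewidth, so we work with an abstract copy in which the blobs are glued along a tree. Throughout this section let $\eps\le1/8$, and put
\[
 m_0=2\tau+2,\qquad \theta=\eps/m_0,\qquad \eta=\eps\theta,\qquad \kappa=\mu+2 .
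\]

\subsection{Networks and their cores}

\begin{definition}[network]
A \emph{network} is a multigraph $N$ of \emph{nodes} and \emph{links}, with a map $\varphi$ from its nodes to $V$. It has two \emph{anchor} nodes $a_1,a_2$, possibly equal, and carries a set of demands. Each carried demand $(i,v)$ has a non-anchor \emph{home} node mapped to $v$, and $\varphi(a_i)$ precedes $v$ in $\pi_i$.

Each link $f$ has a \emph{realization} $\re(f)\subseteq E$ and a \emph{fault set} $\flt(f)\subseteq E$. A link \emph{crosses} $S\subseteq V$ if exactly one of its ends is mapped into $S$. For a link set $U$ and $e\in E$, let $U\ominus e$ consist of the links of $U$ whose fault sets avoid $e$. We require:
\begin{enumerate}[label=(N\arabic*),leftmargin=3em]
\item The treewidth of $N$ is at most $\tau$. At most $3\mu$ link ends are mapped to each vertex, and each edge lies in at most $\mu$ fault sets.
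\item For every $e\in E$, the links of $N\ominus e$ connect all nodes. Two links on a common cycle have disjoint fault sets.
\item If $f$ crosses an $\re(f)$-deficient set $S$, then an edge of $\re(f)\cap\flt(f)$ crosses $S$.
\end{enumerate}
\end{definition}

Informally, a link is a connection that survives the failure of any edge outside its fault set. If $S$ is $K$-deficient, we may choose $e$ with $\delta_K(S)\subseteq\{e\}$, and then (N3) gives
\begin{equation}\label{eq:fault}
 e\in\flt(f)\quad\text{for every link $f$ with $\re(f)\subseteq K$ that crosses $S$.}
\end{equation}

Let $U$ be a nonempty link set. Its \emph{boundary} $\partial U$ consists of the nodes of $U$ that are anchors or meet a link outside $U$. The boundary is never empty. Let $R(U)$ be the set of carried demands whose homes are nodes of $U$ outside $\partial U$. Define
\[
 \re(U)=\bigcup_{f\in U}\re(f),\qquad c(U)=\sum_{f\in U}c(\re(f)).
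\]
The \emph{mass} and the \emph{profit} of $U$ are
\[
 \mass U=w(R(U))+c(U),\qquad \omega(U)=w(R(U))-c(U).
\]
We call $U$ a \emph{segment} if $|\partial U|\le m_0$. For each $U$ fix the following objects.

\paragraph{Parts and skeleton.}
Partition $U$ into at most $4|\partial U|$ segments, its \emph{parts} (Appendix~\ref{app}). A segment is its own only part. Also choose a minimal forest in $U$ that connects every two boundary nodes connected in $U$. Cutting it at boundary nodes and branching nodes gives at most $2|\partial U|$ \emph{skeleton paths}. Let $A(U)$ consist of $\partial U$, the boundaries of the parts, and the ends of the skeleton paths.

\paragraph{Auxiliary graph.}
Let $J(U)$ be the multigraph on $V$ consisting of $H$, a separate copy of $\re(U)$, and one edge $\varphi(a)\varphi(a')$ for each link $aa'\in U$. Loops are omitted. This graph has bounded degree. Choose $\Lambda>2C$ as a function of $|\partial U|$ so that
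\[
 \gamma(U):=\frac{8\kappa C}{\Lambda-2C}\le\frac{\eta}{8|\partial U|}.
\]
Let $Z(U)$ be the set given by Lemma~\ref{lem:closure} for the graph $J(U)$, the set $\varphi(A(U))\cup\{r\}$, and $\Lambda$.

\paragraph{Children and core.}
For each component of $J(U)-Z(U)$, the links of $U$ with both ends mapped into it form a \emph{child} of $U$, provided there are any. The remaining links of $U$ are \emph{core links}; each has an end mapped into $Z(U)$. The demands of $R(U)$ that lie in $R(U')$ for no child $U'$ are \emph{core demands}. They include all demands of $R(U)$ at vertices of $Z(U)$. The mass of the core is
\[
 \mass{\core U}=\mass U-\sum_{U'\text{ child of }U}\mass{U'} .
\]
Links meeting $\partial U$ are core links, so children are proper subsets of $U$.

Let $Z^+(U)$ be $Z(U)$ together with its neighbors in $J(U)$. Boundary nodes of children and homes of core demands meet core links, so they are mapped into $Z^+(U)$. By (N1), (T1), and (T2), both $\tw_{J(U)}(Z^+(U))$ and the boundary size of each child are bounded in terms of $|\partial U|$.

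\subsection{Compressing and detaching a link set}

\begin{lemma}[large cuts are cheap]\label{lem:cheap}
Let $K'\subseteq K\subseteq E$, and let $\mathcal S$ be a set family whose indicator is weakly supermodular. Call $S\in\mathcal S$ \emph{bad} if it is $K$-deficient and $d_{K'}(S)=0$. If $d_{J(U)}(S)>\Lambda$ for every bad set $S$, then there is $P\subseteq\re(U)$ with $c(P)\le\gamma(U)c(U)$ such that no bad set is $(K\cup P)$-deficient.
\end{lemma}
\begin{proof}
The function
\[
 h(S)=\kappa\bigl(2C\,\mathbf 1_{\mathcal S}(S)-C\,d_K(S)-C\,d_{K'}(S)-d_H(S)\bigr)
\]
is weakly supermodular. It is positive exactly on the bad sets, where it lies between $\kappa$ and $2\kappa C$.

Call the edges of $J(U)$ outside its copy of $H$ \emph{optional}. Price a copy of $e\in\re(U)$ at $c_e$ and the edge of a link $f$ at $c(\re(f))$. The total price is at most $2c(U)$. More than $\Lambda-2C$ optional edges cross each bad set, so the constant vector $2\kappa C/(\Lambda-2C)\le1$ covers $h$. Theorem~\ref{thm:jain} gives optional edges of price at most $\gamma(U)c(U)$ that cross each bad set at least $\kappa$ times. Let $P$ consist of the chosen edges of $\re(U)$ and the realizations of the chosen links.

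Suppose a bad set were $(K\cup P)$-deficient. Then at most one chosen edge of $\re(U)$ crosses it. By \eqref{eq:fault} and (N1), at most $\mu$ chosen links cross it. This contradicts $\kappa=\mu+2$.
\end{proof}

The next lemma says that the rest of the network needs little more than the core of $U$.

\begin{lemma}[compression]\label{lem:compress}
There is $K_U\subseteq\re(U)$, costing at most $\eta c(U)$ more than the core links of $U$, with the following property. Replace $U$ by one new link for each skeleton path, with realization $K_U$ and a suitable fault set. Discard $R(U)$ and the nodes of $U$ that are neither boundary nodes nor ends of skeleton paths. The result is a network. Moreover, surviving nodes connected in $U\ominus e$ are connected by new links whose fault sets avoid $e$.
\end{lemma}
\begin{proof}
The fault set of a new link is the union of the fault sets of the bridges of $U$ on its skeleton path. If two surviving nodes are connected in $U\ominus e$, then no bridge of $U$ on the forest path between them has $e$ in its fault set. This proves the last statement, and with it the first half of (N2). The new graph arises from a subgraph of $N$ by suppressing paths. Hence (N1) and the second half of (N2) also persist.

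For (N3), let $K$ be the union of the realizations of the core links. Fix a new link $f=aa'$, put $K'=K\cap\flt(f)$, and let $\mathcal S$ consist of the sets separating $\varphi(a)$ from $\varphi(a')$. We check the hypothesis of Lemma~\ref{lem:cheap}.

Let $S\in\mathcal S$ be $K$-deficient with $d_{J(U)}(S)\le\Lambda$. Its cut in $J(U)$ contains a bond separating $\varphi(a)$ from $\varphi(a')$. A side $S'$ of this bond is again $K$-deficient, and by the choice of $Z(U)$ every link of $U$ crossing $S'$ is a core link. Some link of the skeleton path crosses $S'$, so $\delta_K(S')=\{e\}$ for an edge $e$. By \eqref{eq:fault}, the nodes $a$ and $a'$ are disconnected in $U\ominus e$.

By (N2), a link that has $e$ in its fault set and lies on a cycle of $U$ can be bypassed in $U\ominus e$. So some bridge of $U$ on the skeleton path has $e$ in its fault set. Thus $e\in K'$, and $S$ is not bad.

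Add to $K$ the set $P$ from Lemma~\ref{lem:cheap} for each of the at most $2|\partial U|$ new links. The resulting set $K_U$ satisfies (N3) and the cost bound.
\end{proof}

Conversely, the demands outside the core of $U$ need little from the rest of the network.

\begin{lemma}[detachment]\label{lem:detach}
Let $K\subseteq\re(U)$, and let $R\subseteq R(U)$ contain no core demand of $U$. Suppose that, for each $b\in R$, every $K$-deficient $b$-set meets $\varphi(A(U))$. Then $K\cup P$ serves $R$ for some $P$ with $c(P)\le2\gamma(U)c(U)$.
\end{lemma}
\begin{proof}
Fix $i$, and let $\mathcal S$ consist of all $(i,v)$-sets with $(i,v)\in R$. Consider two nonempty sets. If the $\pi_i$-first vertex of one lies in the other, their union and intersection have the same two first vertices as they do. Otherwise their two differences do. So the indicator of $\mathcal S$ is weakly supermodular.

Suppose a $K$-deficient $(i,v)$-set in $\mathcal S$ has at most $\Lambda$ crossing edges in $J(U)$. By Lemma~\ref{lem:bond}, we may assume that its cut is a bond with an edge at $v$. The set meets $\varphi(A(U))$ and avoids $r$. Hence $v\in Z(U)$, and $(i,v)$ is a core demand, a contradiction. Now apply Lemma~\ref{lem:cheap} with $K'=\emptyset$, once for each $i$.
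\end{proof}

\subsection{Boundedly many layers have bounded width}

Let $U$ be a segment. Put $\cU_0=\{U\}$, and let $\cU_{l+1}$ consist of the children of the members of $\cU_l$. Fix $1\le j\le\lceil1/\eta\rceil$. All members of $\cU_0,\dots,\cU_j$ have bounded boundary.

Let $R^*$ be the set of core demands of the members of $\cU_0,\dots,\cU_{j-1}$. Let $K^*$ be the union of the realizations of their core links and of the sets $K_{U'}$ for $U'\in\cU_j$.

\begin{lemma}[locality]\label{lem:locality}
Let $U'\in\cU_l$ with $l<j$, and let $b\in R^*\cap R(U')$. Every $(K^*\cap\re(U'))$-deficient $b$-set meets $\varphi(\partial U')$. If $U$ consists of all links of $N$, then $K^*$ serves $R^*$.
\end{lemma}
\begin{proof}
Let $S$ be such a set for $b=(i,v)$, and choose $e$ as in \eqref{eq:fault}. Follow a path in $N\ominus e$ from the home of $b$ toward $a_i$ until it first meets $\partial U'$. Each maximal subpath inside a member of $\cU_j$ joins two boundary nodes of that member. By Lemma~\ref{lem:compress}, we can replace it by new links whose fault sets avoid $e$.

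All links of the resulting walk are realized in $K^*\cap\re(U')$. By \eqref{eq:fault}, none of them crosses $S$, so the last node is mapped into $S$. If $U'=U$ consists of all links, the same argument applies to the whole path. It gives $\varphi(a_i)\in S$, which is impossible because $\varphi(a_i)$ precedes $v$.
\end{proof}

\begin{lemma}[width bound]\label{lem:width}
If $K_0\supseteq K^*$ serves $R\subseteq R^*$, then some subset of $K_0$ of bounded width serves $R$.
\end{lemma}
\begin{proof}
Suppose that a set $K$ serves $R$ but $K-e$ does not. By Lemma~\ref{lem:bond}, there are $b\in R$ and a $(K-e)$-deficient $b$-set $S$ whose cut is a bond of $H\cup K$. This bond contains $e$ and has at most $2C$ edges. Call $S$ a \emph{witness} for $e$.

We construct sets $K_0\supseteq\dots\supseteq K_j$ serving $R$, and vertex sets $X_l\ni r$ with $\tw_{H\cup K_l}(X_l)$ bounded. Each component $Y$ of $(H\cup K_l)-X_l$ receives a label $U_Y\in\cU_l\cup\{\emptyset\}$ such that
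\begin{enumerate}[label=(\alph*)]
\item $Y$ avoids $\varphi(\partial U_Y)$;
\item every demand of $R$ at a vertex of $Y$ lies in $R(U_Y)$;
\item $K_l$ contains all edges of $K^*\cap\re(U_Y)$ that meet $Y$.
\end{enumerate}
The empty label has no boundary, demands, or realization. For $l=0$, take $X_0=\varphi(\partial U)\cup\{r\}$ and label every component by $U$.

Let $l<j$, and call the edges in (c) \emph{protected}. Obtain $K_{l+1}$ from $K_l$ by deleting unprotected edges for as long as $R$ remains served. Let $S$ be a witness for a remaining unprotected edge. We claim that $S$ meets $X_l$. Otherwise $S$, being connected, lies in one component $Y$. By (c) it is $(K^*\cap\re(U_Y))$-deficient. By (b) and Lemma~\ref{lem:locality} it then meets $\varphi(\partial U_Y)$, contrary to (a).

Since $r\notin S$, each of these bonds splits $X_l$. By Lemma~\ref{lem:closure}, some $X\supseteq X_l$ with bounded $\tw_{H\cup K_{l+1}}(X)$ contains the ends of all remaining unprotected edges. Each component $Y'$ of $(H\cup K_{l+1})-X$ lies in an old component $Y$ and induces a subgraph of $H\cup\re(U_Y)$. Whenever $U_Y\ne\emptyset$, add $Y'\cap Z^+(U_Y)$ to $X$. This gives $X_{l+1}$, whose torso has bounded treewidth by (T1) and (T2).

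If $U_Y\ne\emptyset$, a new component inside $Y$ lies in one component of $J(U_Y)-Z(U_Y)$. Label it by the corresponding child, if there is one. All other new components get the empty label. Properties (a) and (b) follow from the definition of $Z^+$. Property (c) holds because no protected edge was deleted.

For $l=j$, property (b) shows that every demand of $R$ is at a vertex of $X_j$. Let $K\subseteq K_j$ be minimal subject to serving $R$. Every edge of $K$ has a witness, whose bond splits $X_j$. A last application of Lemma~\ref{lem:closure} bounds the width of $K$.
\end{proof}

\subsection{The profit of a network}

Let $W$ be the bound from Lemma~\ref{lem:width}, and assume \eqref{eq:local}. Call a segment $U$ \emph{loose} if $\mass{\core U}<\theta\mass U$. Loose segments can be compressed cheaply. When there are none, mass decays geometrically as we remove cores.

\begin{lemma}[profit bound]\label{lem:profit}
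If no proper subset of a segment $U_0$ is a loose segment, then
\[
 \omega(U_0)\le\mass{\core U_0}+7\eps\mass{U_0}.
\]
The first term can be omitted if $U_0$ consists of all links of $N$.
\end{lemma}
\begin{proof}
We process segments recursively, starting with $U_0$. To process $U$, form its layers and choose $1\le j\le\lceil1/\eta\rceil$ with
\begin{equation}\label{eq:layer}
 \sum_{U'\in\cU_j}\mass{\core U'}\le\eta\mass U .
\end{equation}
This is possible because the cores are disjoint. Then process all parts of the members of $\cU_j$. We call these parts the \emph{successors} of $U$. They are proper subsets of $U$.

Each processed segment $U$ thus arises as a part of a link set $\widehat U$, where $\widehat U_0=U_0$. Let $\ell(U)$ be $2\gamma(\widehat U)c(\widehat U)$ plus the weight of the core demands of $\widehat U$ in $R(U)$.

We have $\partial U\subseteq A(\widehat U)$. By Lemma~\ref{lem:locality}, we may therefore apply Lemma~\ref{lem:detach} to $\widehat U$, the set $K^*$, and the demands of $R^*$ that are not core demands of $\widehat U$. Lemma~\ref{lem:width} and \eqref{eq:local} then give
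\[
 w(R^*)\le c(K^*)+\ell(U).
\]
With the cost bound of Lemma~\ref{lem:compress}, this becomes
\[
 \omega(U)-\ell(U)\le\sum_{U'\in\cU_j}\bigl(\omega(U')+c(\text{core links of }U')+\eta c(U')\bigr).
\]
A demand of $R(U')$ that belongs to none of its parts has its home in $A(U')$, so it is a core demand. Since $U'$ has at most $4|\partial U'|$ parts,
\[
 \omega(U')\le\sum_{U''\text{ part of }U'}\bigl(\omega(U'')-\ell(U'')\bigr)+w(\text{core demands of }U')+\eta c(U').
\]
Combining the last two inequalities with \eqref{eq:layer} gives
\begin{equation}\label{eq:step}
 \omega(U)-\ell(U)\le3\eta\mass U+\sum_{U''\text{ successor of }U}\bigl(\omega(U'')-\ell(U'')\bigr).
\end{equation}

The successors of $U$ have total mass at most $\mass U-\mass{\core U}$. For $U\ne U_0$ this is at most $(1-\theta)\mass U$. So the processed segments have total mass at most $2\mass{U_0}/\theta$, and summing \eqref{eq:step} gives $\omega(U_0)\le\ell(U_0)+6\eps\mass{U_0}$. Finally, $\ell(U_0)\le\mass{\core U_0}+\eps\mass{U_0}$. If $U_0$ consists of all links, then $K^*$ already serves $R^*$ in the first step, and $\ell(U_0)$ can be replaced by zero.
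\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
We may assume that each $B_j$ has an edge and, for $j>1$, meets an earlier blob. Take disjoint copies of the blobs. Identify one node of each later copy with an earlier node that has the same image. The copy of an edge $e$ gets realization and fault set $\{e\}$. Choose copies of the tops of $B$ as anchors, and carry all demands at the other vertices of $B$, with arbitrary homes.

Every cycle lies in the copy of one blob, so this is a network $N$. It satisfies $w(R(N))=w^\circ(B)$ and $c(N)=\sum_jc(B_j)$.

While a loose segment exists, compress an inclusion-minimal one, say $U$. The new links cost at most $2m_0(\theta+\eta)\mass U\le4\eps\mass U$ in total, and $\omega(U)\le8\eps\mass U$ by Lemma~\ref{lem:profit}. Thus the profit of the network drops by at most $12\eps\mass U$, while its mass drops by at least $\mass U/2>0$. There are finitely many networks on the given nodes, so the process ends.

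By Lemma~\ref{lem:profit}, the profit of the final network is at most $7\eps$ times its mass. Hence the initial network satisfies $\omega(N)\le24\eps\mass N$, that is,
\[
 (1-24\eps)\,w^\circ(B)\le(1+24\eps)\sum_jc(B_j).
\]
Rescaling $\eps$ proves the theorem.
\end{proof}

\section{Covering an arbitrary solution}\label{sec:cover}

Throughout this section $F$ is a blob containing $r$. The \emph{terminals} of a blob $U\subseteq F$ are its tops and its vertices that meet edges of $F$ outside $U$. We denote this set by $T(U)$. A \emph{connector} of $U$ is a blob $Q\subseteq U$ that contains $T(U)$. Replacing $U$ by $Q$ in any blob between $U$ and $F$ gives a blob again.

We use the following observation twice. If $k$ edges of a blob $Y$ leave a vertex set $X$, then at most $k$ edges of $Y$ leave each maximal blob of $Y[X]$. Indeed, such an edge either leaves $X$, or it is a bridge of $Y[X]$ with an edge leaving $X$ on its far side.

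\subsection{Cheap connectors and cells}

\begin{lemma}[cheap connectors]\label{lem:connectors}
Let $0<\eta<1$, and let $U\subseteq F$ be a blob with at most $m$ terminals. There are vertex-disjoint blobs $Y_1,\dots,Y_k$ in $U-T(U)$, each with an edge, and connectors $Q_i$ of $Y_i$ such that $\sum_ic(Q_i)\le\eta c(U)$. Moreover, replacing each $Y_i$ by $Q_i$ turns $U$ into a graph whose treewidth is bounded in terms of $m$ and $\eta$.
\end{lemma}
\begin{proof}
Put $\Lambda=\lceil8/\eta\rceil$. For a blob $U'$, apply Lemma~\ref{lem:closure} to the graph $U'$ and the set $T(U')$ to obtain $Z$. The \emph{offspring} of $U'$ are the maximal blobs of $U'-Z$ that have an edge. By (T1) and the observation above, each has a number of leaving edges, and hence of terminals, bounded in terms of $|T(U')|$. Contracting them turns $U'-Z$ into a forest. By (T2), the contracted graph has bounded treewidth.

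Give value $2/\Lambda$ to the edges of the offspring and value one to the other edges of $U'$. A bond splitting $T(U')$ either has more than $\Lambda$ edges or has only edges of value one. So every cut splitting $T(U')$ has value at least two. Theorem~\ref{thm:jain} yields a connector of cost at most
\[
 2\bigl(c(U')-c(\text{offspring of }U')\bigr)+\tfrac\eta2\,c(U').
\]
Take this connector inclusion-minimal. Then each of its edges lies in a two-edge bond of the connector that splits $T(U')$. By Lemma~\ref{lem:closure}, it has bounded treewidth.

Form successive generations of offspring from $U$, and let $c_j$ be the total cost of generation $j$. For some $1\le j\le\lceil4/\eta\rceil$ we have $c_j-c_{j+1}\le\eta c(U)/4$. Let $Y_1,\dots,Y_k$ be that generation. Its connectors cost at most $\eta c(U)$, and $j$ applications of (T3) give the treewidth bound.
\end{proof}

Fix an integer $L\ge3$ and a blob $Y\subseteq F$ with an edge. Partition $V(Y)\setminus T(Y)$ into as few connected sets $X$ with $d_Y(X)\le L$ as possible, and call these sets \emph{cells}. Such a partition exists because singletons qualify.

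\begin{lemma}[small cuts meet few cells]\label{lem:cells}
Every set $S\subseteq V(Y)\setminus T(Y)$ with $d_Y(S)\le L$ meets at most $L(L+1)$ cells.
\end{lemma}
\begin{proof}
Cells are connected, so $S$ splits at most $L$ of them. Treat these cells $X$ one at a time. Since
\[
 d_Y(X\setminus S)+d_Y(S\setminus X)\le d_Y(X)+d_Y(S)\le2L,
\]
we can replace $X$ by $X\setminus S$ or $S$ by $S\setminus X$ and keep the bound $L$. In the end, the union of the cells met by the original set $S$ is partitioned into at most $L+1$ sets, each with at most $L$ leaving edges. Each of these has at most $L$ components, and every component qualifies as a cell. Minimality of the partition gives the bound.
\end{proof}

Each cell is adjacent to at most $L$ others. Consequently there is a number $q=q(L)\ge1$ with the following property for every edge $e$ of $Y$: all connected sets $S\subseteq V(Y)\setminus T(Y)$ with $e\in\delta_Y(S)$ and $d_Y(S)\le L$ together meet at most $q$ cells. Put $M=qL^2$. A blob in $Y$ is \emph{spread} if it contains a terminal of $Y$ or meets at least $M$ cells.

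\subsection{A lossless fractional cover}

Let $Y^*\subseteq Y$ be a blob that has an edge and contains $T(Y)$. Suppose that each cell induces a graph of treewidth at most $g$ in $Y^*$. Put $\Delta=(L+1)M$.

\begin{lemma}[cover by spread blobs]\label{lem:cover}
There is a random multiset of spread blobs in $Y^*$, each having an edge and treewidth bounded in terms of $L$ and $g$, with the following properties. Every edge always lies in at most $\Delta$ members. In expectation, every edge lies in at most $1/2$ members, and every vertex of $Y^*$ lies in at least $1/2$ members.
\end{lemma}
\begin{proof}
Assign arbitrary nonnegative prizes to the vertices and nonnegative prices to the edges. The \emph{gain} of a subgraph is its total prize minus its total price. By the separating hyperplane theorem, it suffices to find one multiset that meets the deterministic requirements and has total gain at least half the gain of $Y^*$.

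Partition $V(Y^*)$ into the vertex sets of as few blobs as possible, where each blob has nonnegative gain and is either a single terminal or not spread. Call these blobs \emph{atoms}. Contract the atoms and delete loops. The resulting graph is connected, bridgeless, and has at least two vertices.

Choose a uniformly random even subgraph of it, that is, a uniformly random element of its cycle space. Each edge is chosen with probability $1/2$. Partition the chosen edges into connected even subgraphs in two steps. First, for each cell, take a maximal even subset of the chosen edges inside that cell, and use its components. Second, decompose the remaining edges into cycles. Expand the atoms in each of these subgraphs to obtain blobs, the \emph{candidates}.

Each atom belongs to a candidate with probability at least $1/2$, and atoms have nonnegative gain. So the expected total gain of the candidates is at least half the gain of $Y^*$. Fix an outcome that achieves this. A candidate that is not spread has negative gain, since it could otherwise replace two or more atoms. Discard all such candidates. It remains to bound treewidth and multiplicity.

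By (T3), a subgraph of $Y^*$ contained in boundedly many cells has bounded treewidth. This applies to the non-terminal atoms. It also applies to the candidates from the first step, because at most $L$ atoms meet a cell without lying inside it. The other candidates are cycles of atoms, and (T3) applies again.

An edge in no atom belongs to at most one candidate. A non-terminal atom meets fewer than $M$ cells, so it belongs to at most $M$ candidates from the first step. After that step, the remaining edges inside any cell form a forest on the atoms. By parity, each leaf of this forest contains the inner end of an edge leaving the cell. So the forest has at most $L$ leaves, and its maximum degree is at most $L$. Counting also the edges that leave cells, the atom has at most $2LM$ remaining edges. It therefore lies on at most $LM$ cycles.
\end{proof}

\begin{theorem}[Jaeger \cite{Jaeger}]\label{thm:jaeger}
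The edges of a bridgeless graph are covered by three even subgraphs. Hence they are covered by cycles that use each edge at most three times.
\end{theorem}

\begin{lemma}[joining a sample]\label{lem:hub}
Let $0<\eps\le1/2$, and let $Q$ be a connector of $Y$. If \eqref{eq:local} holds with $W$ large enough in terms of $C,L,g,\eps$, then
\[
 w^\circ(Y^*)\le(1+4\eps)\Bigl(c(Y^*)+\frac{12}{\eps}\,c(Q)+\frac{36}{\eps L}\,c(Y)\Bigr).
\]
\end{lemma}
\begin{proof}
\emph{The sample.}
Draw $2\Delta$ independent multisets from Lemma~\ref{lem:cover}, and keep each member independently with probability $\eps/(2\Delta)$. Each edge lies in at most $2\Delta^2$ kept members, and in at most $\eps/2$ in expectation.

Let $n_v$ count the kept members containing a vertex $v$ of $Y^*$. Each of them uses at least two of the at most three edges at $v$. Hence $\eps/2\le\mathbb E n_v\le3\eps/4$, and each multiset has at most $3\Delta/2$ members containing $v$. Counting pairs from different multisets and pairs from the same multiset gives
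\[
 \mathbb E[n_v(n_v-1)]\le(\mathbb En_v)^2+\tfrac{3\eps}4\,\mathbb En_v\le\tfrac{3\eps}2\,\mathbb En_v .
\]
Therefore
\begin{equation}\label{eq:hit}
 \Pr[n_v\ge1]\ge\mathbb En_v-\tfrac12\mathbb E[n_v(n_v-1)]\ge(1-\eps)\frac\eps2 .
\end{equation}

\emph{The connection.}
For each kept member that avoids $T(Y)$, choose uniformly one of the at least $M$ cells it meets. Call one of its vertices in that cell a \emph{portal}. Such a member can meet a cell only by using one of the at most $L$ edges leaving it. So each cell contains at most $L/M$ portals in expectation.

Define a vector $y$ on the edges of $Y$. Give value one to the edges of $Q$. Also give value one to $\delta_Y(S)$ for every connected set $S\subseteq V(Y)\setminus T(Y)$ that contains a portal and has $d_Y(S)\le L$. Give value $2/L$ to all other edges. The second rule applies to a fixed edge with probability at most $qL/M=1/L$. Thus the expected cost of $y$ is at most $c(Q)+3c(Y)/L$.

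Consider a cut that splits the set of all terminals and portals. If it splits $T(Y)$, then $Q$ crosses it twice. Otherwise one side avoids $T(Y)$ and contains a portal. The component of this side containing the portal has a cut of value at least two. By Theorem~\ref{thm:jain}, some blob of at most twice the cost of $y$ contains all terminals and portals. Cover it by cycles using Theorem~\ref{thm:jaeger}; if it is a single vertex, keep that vertex. The expected total cost of the cycles is at most $6c(Q)+18c(Y)/L$.

\emph{The inequality.}
These cycles and the kept members have a connected union. Its tops are those of $Y$, which are also those of $Y^*$. Apply Theorem~\ref{thm:glue} with $\mu=2\Delta^2+3$, take expectations, and use \eqref{eq:hit}:
\[
 (1-\eps)\frac\eps2\,w^\circ(Y^*)\le(1+\eps)\Bigl(\frac\eps2\,c(Y^*)+6c(Q)+\frac{18}{L}\,c(Y)\Bigr).\qedhere
\]
\end{proof}

\subsection{Proof of the exchange theorem}

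Raising costs preserves \eqref{eq:local}, so by a limit argument we may assume that all costs are positive. Let $\eps\le1/4$ and $L=\lceil\eps^{-4}\rceil$. A \emph{region} is a blob in $F$ with an edge and at most $L+2$ terminals. A region $U$ is \emph{reducible} if it has a connector of cost at most $2\eps^2c(U)$.

We first show that, for sufficiently large $W$, every inclusion-minimal reducible region $U$ satisfies
\begin{equation}\label{eq:region}
 w^\circ(U)\le(1+4\eps)(1+73\eps)\,c(U).
\end{equation}

Define blobs called \emph{hubs} recursively, each hub $Y$ with a connector $Q_Y$. The first hub is $U$, with its cheap connector. Given a hub $Y$, form its cells. Let $X$ be a maximal blob with an edge in the graph induced by a cell. At most $L$ edges of $F$ leave $X$, so $X$ is a region. It is properly contained in $U$ and hence not reducible. Apply Lemma~\ref{lem:connectors} to $X$ with $\eta=\eps^4$. The resulting blobs $Y_i$, over all such $X$, are the hubs that follow $Y$. Let $Y^*$ arise from $Y$ by replacing them by their connectors. By (T3), each cell induces a graph of bounded treewidth in $Y^*$. So Lemma~\ref{lem:hub} applies to every hub, with one common value of $W$.

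After the replacement, $X$ has become a connector of $X$, and so it costs more than $2\eps^2c(X)$. Hence the hubs chosen in $X$ cost at most $(1-\eps^2)c(X)$ in total. Summing over all hubs gives
\[
 \sum_Yc(Y)\le\frac{c(U)}{\eps^2},\qquad
 \sum_{Y\ne U}c(Q_Y)\le\eps^2c(U),\qquad
 \sum_Yc(Y^*)\le(1+\eps^2)\,c(U).
\]
In particular, all connectors together cost at most $3\eps^2c(U)$. Connectors retain tops, so each non-top vertex of $U$ is a non-top vertex of some $Y^*$. Summing Lemma~\ref{lem:hub} over all hubs proves \eqref{eq:region}.

Now start with the given spanning subgraph $F$, and repeatedly replace a minimal reducible region $U$ by its cheap connector. As long as the current graph has an edge, it is itself a reducible region, since its only terminal is $r$. The process therefore ends with the single vertex $r$. Each step lowers the cost by at least $(1-2\eps^2)c(U)$ and deletes only non-top vertices of $U$. By \eqref{eq:region}, the total weight of all demands is at most
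\[
 \frac{(1+4\eps)(1+73\eps)}{1-2\eps^2}\,c(F).
\]
Rescaling $\eps$ proves Theorem~\ref{thm:exchange}.\qed

\section{Proof of the main theorem}\label{sec:proof}

For an arc set $D\subseteq\vec E$, let an edge $e$ contribute $0$, $c_e$, or $\frac32c_e$ to the potential $\Phi(D)$ according as $D$ contains zero, one, or two of its orientations. Bidirecting an optimum solution gives a digraph that contains a directed solution. So the initial potential is at most $2\,\OPT$.

Consider a phase of the algorithm in Definition~\ref{def:alg}. The weights from Step~1 sum to $c(H)$. Deleting $R$ lowers the potential by at least $w(R)$, and adding both orientations of $K$ raises it by at most $\frac32c(K)$. Step~2 ensures $w(R)\ge\alpha c(K)$. Hence
\[
 \Phi(D')\le\Phi(D)-w(R)+\frac{w(R)}{1+\eps}\le\Phi(D)-\frac\eps2\,w(R).
\]

Next we bound the repair in Step~3. Let $S\subseteq V-r$ be a nonempty set entered by fewer than two arcs of $D'$. It is a $b$-set for two demands $b$, and both of these arcs enter it. So one of them lies in $R$, and $S$ is not $K$-deficient. Since $d_K(S)\le1$, it follows that $d_H(S)\ge C$.

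Thus value one on $D'$ and value $2/C$ on all other orientations of edges of $H$ give a point in the polytope of Theorem~\ref{thm:edmonds}. By integrality, Step~3 buys arcs outside $D'$ of cost at most $4c(H)/C\le\eps^2c(H)/8$. The potential rises by at most this amount.

Suppose that $c(H)>\frac32(1+\eps)^3\,\OPT$. When Step~2 stops, Theorem~\ref{thm:exchange} applies with costs $\alpha c$ and with the weights of $R$ set to zero. It gives
\[
 c(H)-w(R)\le(1+\eps)\,\alpha\,\OPT<\frac{c(H)}{1+\eps},
\]
and so $w(R)\ge\eps c(H)/2$. The phase therefore lowers the potential by at least
\[
 \frac{\eps^2}4\,c(H)-\frac{\eps^2}8\,c(H)>\frac{\eps^2}8\,\OPT .
\]
The potential is nonnegative, so this cannot happen in all $\lceil16/\eps^2\rceil$ phases. Some phase therefore starts with $c(H)\le\frac32(1+\eps)^3\,\OPT$. Rescaling $\eps$ proves Theorem~\ref{thm:main}.\qed

\section{Forest, path, and matching augmentation}\label{sec:fap}

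Forest Augmentation is the case of 2-ECSS in which the edges of a forest are free and all other edges have unit cost. In Path Augmentation the components of the forest are paths, and in Matching Augmentation the forest is a matching. Theorem~\ref{thm:main} applies directly.

\begin{corollary}[augmentation problems]\label{cor:fap}
For every fixed $\eps>0$, Forest, Path, and Matching Augmentation have deterministic polynomial-time $(3/2+\eps)$-approximation algorithms. This remains true if the purchasable edges have arbitrary nonnegative costs.
\end{corollary}

\section{Discussion}\label{sec:disc}

\paragraph{The factor $3/2$.}
The exchange theorem loses only a factor $1+\eps$, so the constant $3/2$ comes entirely from the potential. A substantially smaller constant would be significant beyond this problem. Duplicating every edge turns the multi-subgraph version into a special case of 2-ECSS. For that version, the classical factor $3/2$ of Frederickson and J\'aJ\'a~\cite{FJ} was improved in~\cite{KKO} by only a tiny constant.

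\paragraph{The cut LP.}
Section~\ref{sec:cover} starts from an integral bridgeless graph. An exchange theorem for fractional solutions, even one losing a factor between one and two, would be a natural route to an integrality gap below two. That would extend the LP-relative guarantees of~\cite{AM,BDS,HK} to all costs.

\paragraph{Higher connectivity and running time.}
The repair step and the dynamic program have evident analogues for fixed connectivity $k\ge3$. Lemma~\ref{lem:cover}, however, depends on cycles being 2-edge-connected, and we have no substitute for it. It would also be valuable to reduce the width $W$, which our proof obtains by iterating treewidth reduction many times.

\appendix
\section{Routine facts on tree decompositions}\label{app}

\paragraph{Recursive bipartition.}
Let a graph have treewidth $t$ and maximum degree $d$. Take a nice tree decomposition with empty root bag. For each tree node, consider the vertices that occur below it but not in its bag. All their outside neighbors lie in the bag, so at most $d(t+1)$ edges leave this set. Going upward, these sets change only by disjoint unions and by adding single vertices. This gives the recursive bipartition used in Proposition~\ref{prop:dp}.

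\paragraph{Fact (T3).}
Take a tree decomposition of the shrunken graph. In each bag, replace every shrunken vertex by the boundedly many ends of leaving edges inside its set. Then attach a tree decomposition of each set, with these ends added to all its bags, at a bag that contains them.

\paragraph{Partition into segments.}
This is the usual closure under lowest common ancestors; see, for example,~\cite{FLMS}. Take a rooted tree decomposition of $U$ of width at most $\tau$, and mark one bag containing each node of $\partial U$. Close the marked bags under lowest common ancestors. At most $2|\partial U|$ bags are now marked. Every component of unmarked bags is adjacent to at most two marked bags, and at most $2|\partial U|$ components are adjacent to two.

Each component adjacent to two marked bags forms a group. Each marked bag forms a group together with the components adjacent only to it. Assign every link to a bag containing its ends, and hence to a group. The boundary nodes of a group lie in at most two marked bags. So the at most $4|\partial U|$ nonempty groups are segments.

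\end{document}
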